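\documentclass[10pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{exa}[thm]{Example}

\newcommand{\af}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\dt}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OI}{\mathcal{O}_{\infty}}
\newcommand{\OT}{\mathcal{O}_{2}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Innb}{\overline{\mathrm{Inn}}}
\newcommand{\AI}{\mathrm{AInn}_0}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Pext}{\mathrm{Pext}}
\newcommand{\sa}{\mathrm{sa}}

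\title[Automatic continuity]{Automorphism groups of Cuntz algebras
  have the automatic continuity property}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 46L40, 03E15; Secondary 22A05, 46L55, 54H11.}

\begin{document}

\begin{abstract}
We show that several groups of symmetries of infinite C*-algebras
have the automatic continuity property:
each of their homomorphisms to a separable topological group
is continuous.

This holds for the automorphism group of the Cuntz algebra~$\mathcal{O}_2$,
which answers a question of Sabok,
and for the automorphism group of any unital Kirchberg algebra~$A$
such that $KK (A, A)$ is countable.
It holds for the asymptotically inner automorphisms
of any separable unital $\mathcal{O}_{\infty}$-stable C*-algebra,
in their natural Polish topology,
and for the unitary group of any properly infinite unital C*-algebra.
For unital Kirchberg algebras satisfying the Universal Coefficient Theorem,
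we determine exactly when it holds
for the group of approximately inner automorphisms.
The main step is a genericity theorem for actions of free groups,
obtained by tensoring with a model action on~$\mathcal{O}_{\infty}$.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}\label{S:Intro}

A topological group has the \emph{automatic continuity property}
if every homomorphism from it to a separable topological group
is continuous.
When $A$ is a separable unital C*-algebra,
we regard $\Aut (A)$ as a Polish group in the point-norm topology.
Unitary groups carry the norm topology.
We obtain four theorems on automatic continuity,
and a genericity theorem on which the first three depend:
\begin{enumerate}
\item\label{I1}
If $A$ is a unital Kirchberg algebra and $KK (A, A)$ is countable,
then $\Aut (A)$ has the automatic continuity property.
This covers the Cuntz algebras $\mathcal{O}_n$ for $2 \leq n \leq \infty$.
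(Theorem~\ref{T:Kirch}.)
\item\label{I2}
Let $A$ be any separable unital C*-algebra with $A \otimes \OI \cong A$,
and let $\AI (A)$ be the group of automorphisms
which are asymptotically inner via a path of unitaries starting at~$1$.
In its natural Polish topology,
$\AI (A)$ has the automatic continuity property.
(Theorem~\ref{T:Main}.)
\item\label{I3}
If $A$ is a unital Kirchberg algebra
satisfying the Universal Coefficient Theorem,
then its group of approximately inner automorphisms
has the automatic continuity property exactly when
$\Pext (K_* (A), K_{* + 1} (A)) = 0$.
(Theorem~\ref{T:Pext}.)
\item\label{I4}
The unitary group of every properly infinite unital C*-algebra
has the automatic continuity property.
(Theorem~\ref{T:Unitary}.)
\item\label{I5}
For $A$ as in~(\ref{I2}) and $n \geq 1$,
among the actions of the free group $\F_n$ by elements of $\AI (A)$
there is a comeager set of mutually cocycle conjugate ones.
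(Theorem~\ref{T:Generic}.)
\end{enumerate}
The countability hypothesis in~(\ref{I1}) cannot simply be omitted
(Example~\ref{E:Fail}).

Automatic continuity says that the topology of a group
is already encoded in its multiplication.
It is known for Polish groups with ample generics~\cite{KR},
for homeomorphism groups of compact manifolds~\cite{Mn},
for the automorphism group of a standard probability space~\cite{BBM},
for the unitary group of a separable Hilbert space
in the strong operator topology~\cite{Ts},
and for the isometry group of the Urysohn space~\cite{Sb}.
At the end of~\cite{Sb},
Sabok asks whether it holds for $\Aut (\OT)$.
Result~(\ref{I1}) says that it does.

The closest earlier results for operator algebras
concern unitary groups.
Dowerk and Thom~\cite{DT}, for type II$_1$ factors,
and Chand and Robert~\cite{CR}, for large classes of C*-algebras,
prove automatic continuity theorems
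in which the target group is required to have
a basis of conjugation invariant neighborhoods of the identity.
That requirement excludes such targets
as the infinite symmetric group and $\Aut (\OT)$ itself,
and it is absent from~(\ref{I4}).
The abstract group $\Aut (\mathcal{O}_n)$ has recently been studied
in~\cite{Ai}.
We know of no earlier example of a simple infinite dimensional
unital C*-algebra whose automorphism group was shown to have
the automatic continuity property.

The theorem of~\cite{KR} does not apply to $\Aut (\OT)$,
since its conjugacy classes are meager~\cite{KLP}.
Following the strategy of~\cite{BBM},
we allow conjugacy up to a perturbation which is small in a finer metric,
here perturbation by a unitary close to~$1$.
Two things must then be shown.
Generic tuples must be conjugate in this weaker sense,
which is the role of~(\ref{I5}),
and the perturbations themselves must be harmless,
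which is the role of~(\ref{I4}).

The idea behind~(\ref{I5}) comes from Phillips~\cite{Ph2}.
If $A$ absorbs a strongly selfabsorbing algebra~$D$,
then $\af \otimes \gm$,
carried back to~$A$ by a suitable isomorphism,
is as close as one likes to~$\af$,
whatever the action $\gm$ on~$D$ may be.
In Proposition~3.10 and Lemma~5.12 of~\cite{Ph2},
$\gm$ is a model with Rokhlin towers,
and the Baire Category Theorem then makes Rokhlin properties generic.
We apply the same device to two actions at once.
We construct a model action of $\F_n$ on~$\OI$
such that any two sufficiently close actions
become almost conjugate, by a small automorphism,
after each is tensored with the model.
The Rokhlin towers are replaced by
an almost equivariant partition of unity indexed by~$\F_n$.

Result~(\ref{I5}) has some overlap with the classification of group actions.
For $n = 1$ and Kirchberg algebras,
it is essentially the combination of Corollary~5.14 of~\cite{Ph2}
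with Nakamura's theorem~\cite{Nk}.
For Kirchberg algebras and general~$n$,
it could presumably be derived from \cite{Sz} and~\cite{GS}.
Our use of amenability and of a quasifree action
to build almost invariant isometries is modeled on those papers,
and the telescoping argument in Proposition~\ref{P:Model}
is of the kind used in \cite{HR} and~\cite{Nk}.
The direct proof given here needs neither simplicity nor nuclearity.

Section~\ref{S:Prelim} collects facts about topological groups
and defines the topology on $\AI (A)$.
Section~\ref{S:Unitary} proves~(\ref{I4}).
The model is built in Section~\ref{S:Model}
and used to prove~(\ref{I5}) in Section~\ref{S:Generic};
these two sections do not depend on Section~\ref{S:Unitary}.
Section~\ref{S:Main} combines (\ref{I4}) and~(\ref{I5})
to get~(\ref{I2}).
Classification theory enters only in Section~\ref{S:Kirch},
which contains (\ref{I1}) and~(\ref{I3}).

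For a unital C*-algebra~$A$,
we write $U (A)$ for the unitary group,
$U_0 (A)$ for its identity component,
and $A_{\sa}$ for the selfadjoint part.
We set $\Ad (u) (a) = u a u^*$ and $[a, b] = a b - b a$.
The closure in $\Aut (A)$ of the group $\Inn (A)$ of inner automorphisms
is $\Innb (A)$.
We call $A$ properly infinite if it is nonzero
and contains two isometries with orthogonal ranges.
A Kirchberg algebra is a separable nuclear purely infinite simple
C*-algebra.
The free generators of $\F_n$ are $g_1, \ldots, g_n$.
Standard facts on Polish groups and Baire category
can be found in~\cite{Ke}.

\section{Steinhaus groups and asymptotically inner
  automorphisms}\label{S:Prelim}

We will establish automatic continuity in the following stronger form,
introduced in~\cite{RS}.

\begin{dfn}\label{D:St}
A subset $W$ of a group $G$ is \emph{countably syndetic}
if $1 \in W$, $W = W^{-1}$,
and countably many left translates of $W$ cover~$G$.
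A topological group is \emph{$k$-Steinhaus}
if $W^k$ is a neighborhood of~$1$ for every countably syndetic set~$W$.
It is \emph{Steinhaus} if it is $k$-Steinhaus for some~$k$.
\end{dfn}

The next two lemmas are well known.

\begin{lem}\label{L:St}
\begin{enumerate}
\item\label{St1}
If $\pi \colon K \to G$ is a homomorphism
and $W \subset G$ is countably syndetic,
then $\pi^{-1} (W^2)$ is countably syndetic.
\item\label{St2}
Steinhaus groups have the automatic continuity property.
\item\label{St3}
A topological group with an open Steinhaus subgroup is Steinhaus.
\end{enumerate}
\end{lem}

\begin{proof}
For~(\ref{St1}),
write $G = \bigcup_m x_m W$,
and choose $k_m \in \pi^{-1} (x_m W)$ whenever this set is not empty.
If $\pi (k) \in x_m W$, then $\pi (k_m^{-1} k) \in W^2$.

For~(\ref{St2}),
let $K$ be $k$-Steinhaus,
let $\pi \colon K \to G$ be a homomorphism with $G$ separable,
and let $V$ be a neighborhood of $1$ in~$G$.
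Choose a symmetric open neighborhood $W$ of~$1$ with $W^{2 k} \subset V$.
It is countably syndetic,
so by~(\ref{St1}) the subset $\pi^{-1} (W^2)^k$ of $\pi^{-1} (V)$
is a neighborhood of~$1$.
For~(\ref{St3}), apply~(\ref{St1}) to the inclusion map.
\end{proof}

\begin{lem}\label{L:Nonmeager}
Let $G$ be a completely metrizable group,
and let $W \subset G$ be countably syndetic.
Then $1$ has an open neighborhood $V$ such that
$W^2 \cap O$ is nonmeager for every nonempty open set $O \subset V$.
In particular, $W^2 \cap V$ is dense in~$V$.
\end{lem}

\begin{proof}
The set $W$ is nonmeager.
By the Banach Category Theorem,
there is a nonempty open set $O_0$
such that $W$ is nonmeager in each nonempty open subset of~$O_0$.
Set $V = O_0^{-1} O_0$,
and let $O \subset V$ be nonempty and open.
The set of $x \in O_0$ with $x O \cap O_0 \neq \varnothing$
is nonempty and open, so it contains some $w \in W$.
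Then $W \cap w O$ is nonmeager,
and hence so is $w^{-1} W \cap O \subset W^2 \cap O$.
\end{proof}

\begin{ntn}\label{N:AInn}
Let $A$ be a separable unital C*-algebra.
An automorphism $\af$ is \emph{asymptotically inner}
if there is a norm continuous path $(u_t)_{t \in [0, \infty)}$ in $U (A)$
with $\lim_{t \to \infty} \Ad (u_t) = \af$ in $\Aut (A)$.
If also $u_0 = 1$, we call it an \emph{implementing path} for~$\af$.
Let $\AI (A)$ be the group of automorphisms
which have an implementing path.
For a finite set $F \subset A$ and $\ep > 0$,
let $V (F, \ep)$ consist of those $\af \in \AI (A)$
which have an implementing path such that
$\sup_t \| [u_t, a] \| < \ep$ for all $a \in F$.
\end{ntn}

\begin{lem}\label{L:AInn}
Let $A$ be a separable unital C*-algebra.
\begin{enumerate}
\item\label{AI1}
The sets $V (F, \ep)$ form a basis of open neighborhoods of the identity
for a Polish group topology on $\AI (A)$,
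and the inclusion in $\Aut (A)$ is continuous.
\item\label{AI2}
The map $\Ad \colon U_0 (A) \to \AI (A)$ is continuous.
If $(u_t)$ is an implementing path for~$\af$,
then $\Ad (u_t) \to \af$ in $\AI (A)$.
In particular, $\Ad (U_0 (A))$ is dense.
\item\label{AI3}
If $H$ is a closed subgroup of $\Aut (A)$
containing $\AI (A)$ with countable index,
then $\AI (A)$ is open in~$H$,
and its topology is the point-norm topology.
\end{enumerate}
\end{lem}

\begin{proof}
With the compact-open topologies,
\[
C \big( [0, \infty), \, U (A) \big)
  \times C \big( [0, \infty], \, \Aut (A) \big)
\]
is a Polish group.
The pairs $(u, \theta)$ with $u_0 = 1$
and $\theta_t = \Ad (u_t)$ for $t < \infty$
form a closed subgroup~$P$.
The continuous homomorphism $(u, \theta) \mapsto \theta_{\infty}$
maps $P$ onto $\AI (A)$.
We give $\AI (A)$ the quotient topology.
It is Polish, and the quotient map is open.
The identity of $P$ has a basis of open neighborhoods of the form
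\begin{align*}
\big\{ (u, \theta) \in P \colon \;
 & \| u_t - 1 \| < \ep \mbox{ for $t \leq T$, and} \\
 & \| \theta_t (a) - a \| < \ep
   \mbox{ for $t \in [0, \infty]$ and $a \in F$} \big\}.
\end{align*}
A path can always be made to wait at~$1$ until time~$T$,
so the image of this set is $V (F, \ep)$.
This proves~(\ref{AI1}).

A unitary $u$ near~$1$ is joined to~$1$
by the short path $\exp (t \log u)$,
so $\Ad$ is continuous.
For an implementing path,
the stopped paths $t \mapsto u_{\min (t, T)}$
converge to it in~$P$ as $T \to \infty$.
This gives~(\ref{AI2}).

In~(\ref{AI3}),
the inclusion $\AI (A) \to H$
is a continuous homomorphism of Polish groups with nonmeager range.
By Pettis's Theorem, such a homomorphism is open.
\end{proof}

From now on, $\AI (A)$ always has this topology.

\section{Unitary groups of properly infinite C*-algebras}\label{S:Unitary}

Throughout this section,
$A$ is a properly infinite unital C*-algebra, not necessarily separable,
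and $W \subset U (A)$ is countably syndetic.
We first find a corner whose small unitaries all lie in~$W^{32}$.
We then show that this corner and three slightly tilted copies of it
span~$A$.

We use the fact that the surjective operators between two Banach spaces
form a norm open set, together with the following lemma.

\begin{lem}\label{L:Graves}
Let $E$ be a real Banach space, let $B$ be a unital C*-algebra,
and let $f \colon E \to B$ be a $C^1$ map with values in $U (B)$.
Suppose that $f (0) = 1$ and that $f' (0)$ has range $i B_{\sa}$.
Then $f$ maps every neighborhood of~$0$
onto a neighborhood of $1$ in $U (B)$.
\end{lem}

\begin{proof}
Graves's Theorem~\cite{Gr} states that a $C^1$ map between Banach spaces
is open at each point where its derivative is surjective.
Apply it to $- i \log f$,
which is defined near~$0$ and has values in~$B_{\sa}$.
\end{proof}

\begin{ntn}
For a projection $p \in A$ and $\ep > 0$,
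let $U (p, \ep)$ be the set of $u \in U (A)$
with $u - 1 \in p A p$ and $\| u - 1 \| < \ep$.
\end{ntn}

The diagonal argument and the commutator trick in the next two lemmas
are adapted from \cite{RS} and~\cite{Mn}.

\begin{lem}\label{L:Diag}
Let $q \in A$ be a projection,
and let $p_1, p_2, \ldots \leq q$ be mutually orthogonal projections.
Then there is $m$ with the following property.
For every $x \in U (p_m, 1 / m)$
there is $\widetilde{x} \in W^2$ which commutes with~$p_m$
and satisfies $\widetilde{x} p_m = x p_m$
and $\widetilde{x} - 1 \in q A q$.
\end{lem}

\begin{proof}
Write $U (A) = \bigcup_{m \geq 1} y_m W$.
For $\xi \in \prod_{l \geq 1} U (p_l, 1 / l)$,
the series $\Pi (\xi) = 1 + \sum_l (\xi_l - 1)$
converges in norm to a unitary.
This unitary commutes with each~$p_l$,
and $\Pi (\xi) p_l = \xi_l p_l$ and $\Pi (\xi) - 1 \in q A q$.

There is $m$ such that every $x \in U (p_m, 1 / m)$
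is the $m$-th term of some $\xi$ with $\Pi (\xi) \in y_m W$.
If not, choose for each $m$ an element $\xi_m$ for which this fails;
the resulting $\Pi (\xi)$ lies in none of the sets $y_m W$.
Given~$x$, now choose $\xi$ and $\xi'$
with $\xi_m = x$, $\xi_m' = 1$, and $\Pi (\xi), \Pi (\xi') \in y_m W$.
Take $\widetilde{x} = \Pi (\xi')^* \Pi (\xi)$.
\end{proof}

\begin{lem}\label{L:Corner}
There are an isometry $s \in A$ and $\ep > 0$
such that $U (s s^*, \ep) \subset W^{32}$.
\end{lem}

\begin{proof}
Choose isometries $s_1, s_2, \ldots \in A$ with orthogonal ranges.
Apply Lemma~\ref{L:Diag} to the projections $s_j s_j^* \leq 1$,
getting an index~$m$, and put $q = s_m s_m^*$.
Apply it again to the projections $s_m s_j s_j^* s_m^* \leq q$,
getting an index~$l$.
Set $s = s_m s_l$, $p = s s^*$, and $\ep_0 = \min (1 / m, 1 / l)$.

Let $x, y \in U (p, \ep_0)$.
Use the second application for~$x$,
and the first for $y \in U (q, 1 / m)$.
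We get $\widetilde{x}, \widetilde{y} \in W^2$ of the form
\[
\widetilde{x} = x p + x' + (1 - q)
\qquad \mbox{and} \qquad
\widetilde{y} = y p + (q - p) + y',
\]
with $x' \in (q - p) A (q - p)$ and $y' \in (1 - q) A (1 - q)$.
Hence
\begin{equation}\label{Eq:Comm}
x y x^* y^*
 = \widetilde{x} \widetilde{y} \widetilde{x}^* \widetilde{y}^* \in W^8.
\end{equation}

The algebra $B = p A p$ is isomorphic to~$A$,
so it contains isometries $t_1$ and $t_2$ with orthogonal ranges.
Every element of $B$ is a sum of two commutators, as in~\cite{Po}.
Indeed, $b \mapsto t_1 b t_1^* + t_2 b t_2^*$ is contractive,
so the map
\[
b \mapsto 2 b - t_1 b t_1^* - t_2 b t_2^*
  = [t_1^*, t_1 b] + [t_2^*, t_2 b]
\]
is invertible on~$B$.
Let $k_1, \ldots, k_4$ be the real and imaginary parts of $t_1$ and~$t_2$.
Then $B = \sum_j [k_j, B]$.
Taking selfadjoint parts, we see that
$(h_j) \mapsto - \sum_j i [k_j, h_j]$
maps $B_{\sa}^4$ onto~$B_{\sa}$.
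This operator is the norm limit, as $\lambda \to 0$, of
\[
(h_j) \mapsto \frac{1}{\lambda} \sum_{j = 1}^4
   \big( h_j - e^{i \lambda k_j} h_j e^{- i \lambda k_j} \big).
\]
Fix $\lambda > 0$ so small that the last operator is surjective
and the unitaries $y_j = e^{i \lambda k_j} \in A$ lie in $U (p, \ep_0)$.
For $h \in B_{\sa}^4$, put
\[
f (h) = \prod_{j = 1}^4 e^{i h_j} y_j e^{- i h_j} y_j^*.
\]
Then $f (0) = 1$ and $f' (0) h = i \sum_j (h_j - y_j h_j y_j^*)$.
By~(\ref{Eq:Comm}), $f (h) \in W^{32}$ for small~$h$.
Now apply Lemma~\ref{L:Graves} to the map $h \mapsto f (h) p \in U (B)$.
\end{proof}

\begin{thm}\label{T:Unitary}
Let $A$ be a properly infinite unital C*-algebra.
Then $U (A)$ is $140$-Steinhaus,
and so has the automatic continuity property.
\end{thm}

\begin{proof}
Let $W \subset U (A)$ be countably syndetic.
Take $V$ as in Lemma~\ref{L:Nonmeager},
take $s$ as in Lemma~\ref{L:Corner},
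and set $p = s s^*$.
The element $x = (1 - p) s^*$ is a partial isometry
with $x x^* = 1 - p$,
and $e = x^* x$ satisfies $e \leq p$.
Let $\zeta_1, \zeta_2, \zeta_3$ be the cube roots of unity.
Choose $\theta \in (0, \pi / 2)$ so small that the unitaries
\[
z_j = \exp \big( \theta (\zeta_j x - \overline{\zeta_j} x^*) \big),
\qquad j = 1, 2, 3,
\]
lie in~$V$, and set $z_0 = 1$.

Write $\sigma = \sin \theta$ and $c = p - e + (\cos \theta) e$.
Then $c$ is invertible in $p A p$,
and $z_j p = c + \zeta_j \sigma x$ for $j = 1, 2, 3$.
For $a \in p A p$ we therefore have
\[
z_j a z_j^*
 = (c a c + \sigma^2 x a x^*) + \zeta_j \sigma x a c
     + \overline{\zeta_j} \sigma c a x^*.
\]
The linear span of these three elements contains
$x a c$, $c a x^*$, and $c a c + \sigma^2 x a x^*$.
Since $x (p A p) = (1 - p) A p$ and $x (p A p) x^* = (1 - p) A (1 - p)$,
the map $(a_j) \mapsto \sum_{j = 0}^3 z_j a_j z_j^*$
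from $(p A p)^4$ to $A$ is surjective.

As $W^2 \cap V$ is dense in~$V$,
there are $w_1, w_2, w_3 \in W^2$ such that, with $w_0 = 1$,
the map $(a_j) \mapsto \sum_{j = 0}^3 w_j a_j w_j^*$
is still surjective.
It preserves adjoints,
so it maps $(p A p)_{\sa}^4$ onto~$A_{\sa}$.
Lemma~\ref{L:Graves} thus applies to
\[
f (h) = \prod_{j = 0}^3 w_j e^{i h_j} w_j^*,
\qquad h \in (p A p)_{\sa}^4.
\]
For small~$h$, Lemma~\ref{L:Corner} gives
$f (h) \in W^{32} (W^2 W^{32} W^2)^3 = W^{140}$.
\end{proof}

\section{A model action of the free group}\label{S:Model}

We need the following facts from~\cite{Cu}.
The groups $U (\OI)$ and $U (\OT)$ are connected.
We have $K_0 (\OI) = \Z$, with $[1] = 1$, and $K_0 (\OT) = 0$.
In either algebra,
nonzero projections with the same $K_0$-class
are Murray-von Neumann equivalent,
and a nonzero projection $e$ is the sum of
any given finite number of nonzero orthogonal projections
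with any prescribed classes that add up to~$[e]$.
In particular, if $q \in \OI$ is a nonzero projection with $[q] = 0$,
then $q \OI q$ contains $\OT$ unitally.
We also use the isomorphisms
$\OT \otimes \OT \cong \OT$ and $\OI \otimes \OI \cong \OI$,
and the fact that all automorphisms of $\OI$ are approximately inner.
For these, see \cite{Rd} and~\cite{TW}.

The first lemma is a finite form of the amenability
of the boundary action of~$\F_n$.
Its connectedness assertion
will let us realize this action inside~$\OI$
with no obstruction from K-theory.
The group $\F_n$ acts on probability measures on $\F_n$
by left translation.

\begin{lem}\label{L:Measures}
Let $n \geq 1$ and $\eta > 0$.
There is a nonempty finite set $Z$
of finitely supported probability measures on~$\F_n$
such that, for $i = 1, \ldots, n$,
the bipartite graph on two copies of~$Z$ with edge set
\[
E_i = \big\{ (\mu, \nu) \in Z \times Z \colon
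          \| g_i \mu - \nu \|_1 < \eta \big\}
\]
is connected.
\end{lem}

\begin{proof}
Choose an integer $L > 8 / \eta$.
For an infinite reduced word $\xi$ in the generators and their inverses,
let $\mu_{\xi}$ be the uniform distribution
on the initial segments of $\xi$ of lengths $1, \ldots, L$.
If $g = g_i^{\pm 1}$,
then $g \mu_{\xi}$ is the uniform distribution
on the initial segments of the reduced form of $g \xi$
of lengths either $2, \ldots, L + 1$ or $0, \ldots, L - 1$.
Thus $\| g \mu_{\xi} - \mu_{g \xi} \|_1 \leq 2 / L < \eta / 4$.

There are only finitely many measures~$\mu_{\xi}$,
so their convex hull $K$ is compact.
Choose a finite set $Z \subset K$
such that the open balls of radius $\eta / 4$ about its points cover~$K$.
Then for $\mu \in Z$ and $g = g_i^{\pm 1}$
there is $\nu \in Z$ with $\| g \mu - \nu \|_1 < \eta / 2$.
The case $g = g_i^{-1}$ shows that every right vertex has a neighbor.
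The case $g = g_i$ shows that
two left vertices at distance less than $\eta / 2$
have a common neighbor.
Finally, because $K$ is connected,
any two points of $Z$ are joined by a chain in~$Z$
whose steps have length less than $\eta / 2$.
\end{proof}

\begin{lem}\label{L:Model}
Let $n \geq 1$ and $\eta > 0$.
There are a finite set $S \subset \F_n$,
elements $x_g \in \OI$ for $g \in \F_n$,
with $x_g = 0$ for $g \not\in S$,
and unitaries $w_1, \ldots, w_n \in \OI$,
such that the following hold for every unital C*-algebra~$B$
and every family $(b_g)_{g \in \F_n}$ in~$B$:
\begin{enumerate}
\item\label{M1}
$\big\| \sum_g b_g \otimes x_g \big\| \leq \max_{g \in S} \| b_g \|$.
\item\label{M2}
If the $b_g$ are unitary,
then $\sum_g b_g \otimes x_g$ is an isometry,
and for $i = 1, \ldots, n$ we have
\[
\Big\| \sum_g b_{g_i g} \otimes w_i x_g w_i^*
      - \sum_g b_g \otimes x_g \Big\| < \eta.
\]
\end{enumerate}
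\end{lem}

\begin{proof}
Apply Lemma~\ref{L:Measures} with $\eta^2$ in place of~$\eta$,
and let $S$ be the union of the supports of the measures in~$Z$.
Choose nonzero projections $e_{\mu} \in \OI$, for $\mu \in Z$,
with sum~$1$.
Set
\[
c_g = \sum_{\mu \in Z} \mu (g)^{1/2} e_{\mu}.
\]
Then $\sum_g c_g^2 = 1$.

Fix~$i$.
Since the graph is connected,
there are integers $k (\mu, \nu)$, for $(\mu, \nu) \in E_i$,
whose sum over the edges at any vertex~$\mu$, left or right,
is $[e_{\mu}]$.
(Solve on a spanning tree, starting from its leaves.
The last equation holds because both sides of the graph have total~$1$.)
So there are nonzero projections $p_{\mu, \nu}$ and $q_{\mu, \nu}$,
both of class $k (\mu, \nu)$,
with $e_{\mu} = \sum_{\nu} p_{\mu, \nu}$
and $e_{\nu} = \sum_{\mu} q_{\mu, \nu}$.
Adding up partial isometries,
we get a unitary $y_i \in \OI$
with $y_i p_{\mu, \nu} y_i^* = q_{\mu, \nu}$ for all $(\mu, \nu) \in E_i$.
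Put $d_{i, g} = y_i c_{g_i^{-1} g} y_i^* - c_g$.
Then
\[
d_{i, g} = \sum_{(\mu, \nu) \in E_i}
   \big( (g_i \mu) (g)^{1/2} - \nu (g)^{1/2} \big) q_{\mu, \nu},
\]
and therefore
\begin{equation}\label{Eq:d}
\Big\| \sum_g d_{i, g}^2 \Big\|
 \leq \max_{(\mu, \nu) \in E_i} \| g_i \mu - \nu \|_1 < \eta^2.
\end{equation}

Index the standard generating isometries of $\OI$ as $(s_g)_{g \in \F_n}$,
and define $\lambda_i \in \Aut (\OI)$ by $\lambda_i (s_g) = s_{g_i g}$.
We work in $\OI \otimes \OI \cong \OI$.
Set $x_g = s_g \otimes c_g$ and $\gm_i = \lambda_i \otimes \Ad (y_i)$.
For any finitely supported family $(d_g)$ of selfadjoint elements of~$\OI$,
the element $X = \sum_g b_g \otimes s_g \otimes d_g$ satisfies
$X^* X = \sum_g b_g^* b_g \otimes 1 \otimes d_g^2$.
Taking $d_g = c_g$, we get~(\ref{M1}) and the first part of~(\ref{M2}).
Also
\[
\sum_g b_{g_i g} \otimes \gm_i (x_g) - \sum_g b_g \otimes x_g
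 = \sum_g b_g \otimes s_g \otimes d_{i, g},
\]
and for unitary $b_g$ the norm of this element is
$\big\| \sum_g d_{i, g}^2 \big\|^{1/2}$.
As $\gm_i$ is approximately inner,
(\ref{Eq:d}) allows us to choose a unitary $w_i$ with
\[
\sum_{g \in S} \| w_i x_g w_i^* - \gm_i (x_g) \|
 < \eta - \Big\| \sum_g d_{i, g}^2 \Big\|^{1/2}.
\]
This gives the rest of~(\ref{M2}).
\end{proof}

\begin{lem}\label{L:Path}
For every $\ep > 0$ there is $\dt > 0$ with the following property.
If $B$ is a unital C*-algebra and $v \in U (B)$,
then there is a continuous path $(v_t)_{t \in [0, 1]}$
in $U (B \otimes \OT)$ from $1$ to $v \otimes 1$
such that $\| [v_t, \, a \otimes 1] \| < \ep$
whenever $t \in [0, 1]$ and $a \in B$ satisfies
$\| a \| \leq 1$ and $\| [v, a] \| \leq \dt$.
\end{lem}

\begin{proof}
For a projection $p \in \OT$,
let $\ell_p \in C (\T, \OT)$ be the unitary
$\ell_p (\zeta) = \zeta p + 1 - p$.
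All projections other than $0$ and $1$ are unitarily equivalent,
and $U (\OT)$ is connected.
So for such $p$ the class $c$ of $\ell_p$
modulo $U_0 (C (\T, \OT))$ does not depend on~$p$.
Splitting $p$ into two nonzero projections gives $c = c^2$,
so $c$ is trivial.
Splitting~$1$ in the same way,
we find a path $(\omega_t)$ of unitaries in $C (\T) \otimes \OT$
from $1$ to~$\ell_1$.

Let $v_t$ be the image of $\omega_t$
under the homomorphism $f \otimes x \mapsto f (v) \otimes x$.
By compactness, every $\omega_t$ is within $\ep / 4$
of one of finitely many Laurent polynomials
$\sum_k \zeta^k \otimes a_k$.
If $C$ bounds the corresponding sums $\sum_k | k | \, \| a_k \|$,
then $\| [v_t, \, a \otimes 1] \| \leq \ep / 2 + C \| [v, a] \|$
for $\| a \| \leq 1$.
The constant $C$ depends only on~$\ep$.
\end{proof}

In the next proposition,
it is essential that $S$ and $\dt$
do not depend on the length of the homotopy~$(\pi_t)$.

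\begin{prp}\label{P:Model}
Let $n \geq 1$, let $\ep > 0$, and set $D = \OI \otimes \OI$.
There are a finite set $S \subset \F_n$, a number $\dt > 0$,
and $w_1, \ldots, w_n \in U (D)$ with the following property.
Let $B$ be a unital C*-algebra,
and let $F = F^*$ be a finite subset of its unit ball.
Let $\pi_t \colon \F_n \to U (B)$, for $t \in [0, 1]$,
be homomorphisms such that each $\pi_t (g)$ depends continuously on~$t$,
and suppose that
\[
\big\| [\pi_t (g) \pi_0 (g)^*, \, a] \big\| < \dt
\]
for $t \in [0, 1]$, $g \in S$, and $a \in F$.
Then there is a continuous path $(v_t)_{t \in [0, 1]}$ in $U (B \otimes D)$,
with $v_0 = 1$, such that:
\begin{enumerate}
\item\label{PM1}
$\| [v_t, \, a \otimes 1] \| < \ep$ for $t \in [0, 1]$ and $a \in F$.
\item\label{PM2}
$\| (\pi_1 (g_i) \otimes w_i) v_1 - v_1 (\pi_0 (g_i) \otimes w_i) \| < \ep$
for $i = 1, \ldots, n$.
\end{enumerate}
\end{prp}

\begin{proof}
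Set $\eta = \ep / 22$,
and take $S$, $x_g$, and $w_i$ from Lemma~\ref{L:Model}.
The unitaries required in the statement will be the $w_i \otimes 1$.
Apply Lemma~\ref{L:Path} with $\ep / 2$ in place of~$\ep$,
and call the resulting number $20 \dt$.

For $z$ in a tensor product whose first factor is~$B$,
write $N (z) = \max_{a \in F} \| [z, \, a \otimes 1] \|$.
For $n$-tuples $X$ and $Y$ of unitaries,
write $\Delta_{X, Y} (z) = \max_i \| Y_i z - z X_i \|$.
Both are seminorms.
We have $N (z^*) = N (z)$ and $\Delta_{Y, X} (z^*) = \Delta_{X, Y} (z)$,
and for contractions $y$ and~$z$ we have
\[
N (y z) \leq N (y) + N (z)
\qquad \mbox{and} \qquad
\Delta_{X, Y'} (y z) \leq \Delta_{Y, Y'} (y) + \Delta_{X, Y} (z).
\]
For a homomorphism $\rho \colon \F_n \to U (B)$,
let $X (\rho)$ be the tuple $(\rho (g_i) \otimes w_i)_i$
in $B \otimes \OI$,
tensored with the identity of any further factor.

We first solve the problem with $\OT$
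in place of the second copy of~$\OI$.
Let $\rho$ and $\rho'$ be any two of the homomorphisms~$\pi_t$,
and abbreviate $X = X (\rho)$ and $X' = X (\rho')$.
Set
\[
z = \sum_g \rho' (g) \rho (g)^* \otimes x_g
\qquad \mbox{and} \qquad
z' = \sum_g \rho (g) \rho' (g)^* \otimes x_g.
\]
We have
$X_i' z X_i^*
 = \sum_g \rho' (g_i g) \rho (g_i g)^* \otimes w_i x_g w_i^*$,
and similarly for~$z'$.
By Lemma~\ref{L:Model}(\ref{M2}),
$z$ and $z'$ are isometries with
$\Delta_{X, X'} (z) < \eta$ and $\Delta_{X', X} (z') < \eta$.
Moreover, $N (z), N (z') \leq 2 \dt$ by Lemma~\ref{L:Model}(\ref{M1}),
because $\rho' (g) \rho (g)^*$ is the product of
$\rho' (g) \pi_0 (g)^*$ and $(\rho (g) \pi_0 (g)^*)^*$.

Let $r_1, r_2$ be the standard generators of~$\OT$.
In $(B \otimes \OI) \otimes \OT$, define
\begin{align*}
y_1 & = z \otimes r_1, & y_2 & = 1 + z z^* \otimes (r_2 - 1), \\
y_1' & = z' \otimes r_1, & y_2' & = 1 + z' (z')^* \otimes (r_2 - 1).
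\end{align*}
Each of the pairs $(y_1, y_2)$ and $(y_1', y_2')$
consists of isometries whose range projections add up to~$1$.
Hence
\[
v (\rho, \rho') = y_1 (y_2')^* + y_2 (y_1')^*
\]
is unitary.
The numbers $\Delta_{X, X'} (y_1)$ and $\Delta_{X', X} (y_1')$
are at most~$\eta$,
while $\Delta_{X', X'} (y_2)$ and $\Delta_{X, X} (y_2')$
are at most~$4 \eta$.
Estimating $N$ in the same way, we get
\begin{equation}\label{Eq:v}
\Delta_{X (\rho), X (\rho')} (v (\rho, \rho')) \leq 10 \eta
\qquad \mbox{and} \qquad
N (v (\rho, \rho')) \leq 20 \dt.
\end{equation}
By Lemma~\ref{L:Path},
in $B \otimes \OI \otimes \OT \otimes \OT$
there is a path of unitaries from $1$ to $v (\rho, \rho') \otimes 1$
along which $N < \ep / 2$.
For each nonzero projection $q \in \OI$ with $[q] = 0$,
fix a unital embedding of $\OT \otimes \OT$ in $q \OI q$,
and let $v_q (\rho, \rho') \in B \otimes \OI \otimes q \OI q$
be the image of $v (\rho, \rho') \otimes 1$.

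We now return to~$D$.
Choose $0 = t_0 < t_1 < \cdots < t_m = 1$
such that the homomorphisms $\rho_k = \pi_{t_k}$ satisfy
$\| \rho_k (g_i) - \rho_{k - 1} (g_i) \| < \eta$ for all $i$ and~$k$.
Choose nonzero projections $p_0, p_1, \ldots, p_{2 m} \in \OI$
with sum~$1$ and with $[p_j] = (-1)^j$.
Define tuples of unitaries in $B \otimes D$ by
\[
Y_i = \sum_{j = 0}^{2 m}
     \rho_{\lceil j / 2 \rceil} (g_i) \otimes w_i \otimes p_j
\qquad \mbox{and} \qquad
Y_i' = \sum_{j = 0}^{2 m}
     \rho_{\lfloor j / 2 \rfloor} (g_i) \otimes w_i \otimes p_j.
\]
Then $\Delta_{Y, Y'} (1) < \eta$.
The projections $q (k) = p_{2 k - 1} + p_{2 k}$
and $q' (k) = p_{2 k} + p_{2 k + 1}$ have class zero,
so we may define unitaries
\begin{align*}
v' & = 1 \otimes 1 \otimes p_0
       + \sum_{k = 1}^{m} v_{q (k)} (\rho_0, \rho_k), \\
v'' & = \sum_{k = 0}^{m - 1} v_{q' (k)} (\rho_k, \rho_m)
       + 1 \otimes 1 \otimes p_{2 m}.
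\end{align*}
The elements $v'$, $X (\pi_0)_i$, $Y_i$, and $a \otimes 1$
are block diagonal for the decomposition $1 = p_0 + \sum_k q (k)$.
On the block~$q (k)$ the tuple $Y$ agrees with $X (\rho_k)$,
and on the block~$p_0$ it agrees with $X (\pi_0)$.
Since the norm of a block diagonal element is the largest norm of a block,
(\ref{Eq:v}) gives $\Delta_{X (\pi_0), Y} (v') \leq 10 \eta$.
The other decomposition gives
$\Delta_{Y', X (\pi_1)} (v'') \leq 10 \eta$.
Therefore
\[
\Delta_{X (\pi_0), X (\pi_1)} (v'' v') \leq 21 \eta < \ep.
\]
Working block by block,
we can also join each of $v'$ and $v''$ to~$1$
by a path along which $N < \ep / 2$.
The product of these two paths
satisfies (\ref{PM1}) and~(\ref{PM2}).
\end{proof}

\section{Generic tuples of automorphisms}\label{S:Generic}

In this section and the next,
$A$ is a nonzero separable unital C*-algebra
such that $A \otimes \OI \cong A$,
and $G = \AI (A)$.
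As before, $D = \OI \otimes \OI$.

\begin{ntn}\label{N:Gamma}
For $n \geq 1$, let $\Gamma_n$ be the Polish group $U_0 (A)^n \rtimes G$.
It acts continuously on $G^n$ by
\[
(u_1, \ldots, u_n, h) \cdot (\af_1, \ldots, \af_n)
 = \big( \Ad (u_i) \circ h \circ \af_i \circ h^{-1} \big)_{i = 1}^n.
\]
A tuple $\af \in \Aut (A)^n$ determines an action $g \mapsto \af (g)$
of $\F_n$ on~$A$, with $\af (g_i) = \af_i$.
Since $\F_n$ is free,
tuples in the same $\Gamma_n$-orbit give cocycle conjugate actions.
\end{ntn}

The following lemma is the form in which we use the idea of~\cite{Ph2}.

\begin{lem}\label{L:Absorb}
There are isomorphisms $\psi_k \colon A \otimes D \to A$
such that $\psi_k (a \otimes 1) \to a$ for all $a \in A$.
For any such sequence, any $b \in U_0 (A)$, and any $w \in U (D)$,
we have $\psi_k (b \otimes w) \in U_0 (A)$
and $\Ad (\psi_k (b \otimes w)) \to \Ad (b)$ in~$G$.
\end{lem}

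\begin{proof}
The algebra $D \cong \OI$ is strongly selfabsorbing.
So $a \mapsto a \otimes 1$ is approximately unitarily equivalent
to an isomorphism from $A$ to $A \otimes D$ (see~\cite{TW}),
and this gives the~$\psi_k$.

Choose a path $(w_t)$ in $U (D)$ from $1$ to~$w$.
For $a \in A$,
\[
\sup_t \big\| [\psi_k (1 \otimes w_t), \, a] \big\|
 \leq 2 \| \psi_k (a \otimes 1) - a \| \to 0.
\]
Hence $\Ad (\psi_k (1 \otimes w))$ converges to the identity in~$G$.
Also $\Ad (\psi_k (b \otimes 1)) \to \Ad (b)$ in~$G$,
by Lemma~\ref{L:AInn}(\ref{AI2}).
\end{proof}

We recall a criterion of Rosendal.

\begin{thm}[Proposition~3.2 of~\cite{BMT}]\label{T:Ros}
Let a Polish group $\Gamma$ act continuously on a Polish space~$X$,
with a dense orbit.
Suppose that for every neighborhood $N$ of $1$ in~$\Gamma$
and every nonempty open set $O \subset X$,
there is a nonempty open set $O' \subset O$
such that $N \cdot O_1 \cap O_2 \neq \varnothing$
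for all nonempty open sets $O_1, O_2 \subset O'$.
Then there is a comeager orbit.
\end{thm}

\begin{thm}\label{T:Generic}
Let $A$ be a separable unital C*-algebra with $A \otimes \OI \cong A$,
and let $n \geq 1$.
Then the action of $\Gamma_n$ on $\AI (A)^n$ has a comeager orbit.
\end{thm}

\begin{proof}
All orbits are dense, by Lemma~\ref{L:AInn}(\ref{AI2}).
Let $N$ and $O$ be as in Theorem~\ref{T:Ros}.
Choose $\ep \in (0, 1)$
and a finite subset $F = F^*$ of the unit ball of~$A$
such that $N$ contains every $(u_1, \ldots, u_n, h)$
with $\max_i \| u_i - 1 \| < \ep$ and $h \in V (F, 3 \ep)$.
Take $S$, $\dt$, and $w_1, \ldots, w_n$ from Proposition~\ref{P:Model}.

Fix $\af \in O$.
For each $g \in \F_n$, the map $\theta \mapsto \theta (g)$
from $\Aut (A)^n$ to $\Aut (A)$ is continuous.
So $\af$ has a neighborhood $\Omega$ in $\Aut (A)^n$ such that
\begin{equation}\label{Eq:Omega}
\big\| \big( \theta (g) \circ \theta' (g)^{-1} \big) (a) - a \big\| < \dt
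\end{equation}
for all $\theta, \theta' \in \Omega$, $g \in S$, and $a \in F$.
Next, choose a neighborhood $\Omega'$ of $\af$ in $\Aut (A)^n$,
a finite set $F_1 \subset A$, and $\ep_1 > 0$,
such that $(\kappa_i \circ \theta_i)_i \in \Omega$
whenever $\theta \in \Omega'$
and the automorphisms $\kappa_i$ satisfy
$\| \kappa_i (a) - a \| < \ep_1$ for all $a \in F_1$.
Finally, choose an open neighborhood $O' \subset O \cap \Omega'$
of $\af$ in~$G^n$
such that $\gm_i \circ \bt_i^{-1} \in V (F_1, \ep_1)$
for all $\bt, \gm \in O'$ and all~$i$.

Let $O_1, O_2 \subset O'$ be nonempty and open.
Choose $b_i \in U_0 (A)$ such that $\bt = (\Ad (b_i))_i$ is in~$O_1$,
and choose any $\gm \in O_2$.
Let $(u_{i, t})_{t \geq 0}$ be an implementing path
for $\gm_i \circ \bt_i^{-1}$
with $\| [u_{i, t}, a] \| < \ep_1$ for all $t$ and all $a \in F_1$.
By Lemma~\ref{L:AInn}(\ref{AI2}),
there is $T$ such that the unitaries $c_i = u_{i, T} b_i$
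satisfy $(\Ad (c_i))_i \in O_2$.
For $t \in [0, 1]$,
define $\pi_t \colon \F_n \to U (A)$ by $\pi_t (g_i) = u_{i, t T} b_i$.
Each tuple $(\Ad (\pi_t (g_i)))_i$ lies in~$\Omega$,
so (\ref{Eq:Omega}) is the hypothesis of Proposition~\ref{P:Model}.
We obtain a path $(v_t)$ in $U (A \otimes D)$, starting at~$1$,
with $\| [v_t, \, a \otimes 1] \| < \ep$ for $a \in F$
and
\begin{equation}\label{Eq:Int}
\| (c_i \otimes w_i) v_1 - v_1 (b_i \otimes w_i) \| < \ep
\end{equation}
for $i = 1, \ldots, n$.

By Lemma~\ref{L:Absorb},
there is an isomorphism $\psi \colon A \otimes D \to A$
such that $\| \psi (a \otimes 1) - a \| < \ep$ for $a \in F$ and
\[
\bt' = \big( \Ad (\psi (b_i \otimes w_i)) \big)_i \in O_1,
\qquad
\gm' = \big( \Ad (\psi (c_i \otimes w_i)) \big)_i \in O_2.
\]
Set
\[
h = \Ad (\psi (v_1))
\qquad \mbox{and} \qquad
y_i = \psi \big( (c_i \otimes w_i) v_1 (b_i \otimes w_i)^* v_1^* \big).
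\]
The path $\psi (v_t)$ shows that $h \in V (F, 3 \ep)$,
and $\| y_i - 1 \| < \ep$ by~(\ref{Eq:Int}).
Thus $(y_1, \ldots, y_n, h) \in N$,
and this element sends $\bt'$ to~$\gm'$.
Theorem~\ref{T:Ros} now applies.
\end{proof}

\section{Automatic continuity for asymptotically inner
  automorphisms}\label{S:Main}

In this section we write the product in $G$ by juxtaposition.

\begin{ntn}
Let $C_n \subset G^n$ be the comeager orbit of Theorem~\ref{T:Generic},
and let $C_0$ consist of the empty tuple.
For $\af, \bt \in G$, set
\[
\partial (\af, \bt)
 = \inf \big\{ \| u - 1 \| \colon
      \mbox{$u \in U (A)$ and $\af = \Ad (u) \bt$} \big\}
 \in [0, \infty].
\]
This function is symmetric, satisfies the triangle inequality,
and is invariant under left and right translation.
For $E \subset G$, we write
$\partial (\af, E) = \inf_{\bt \in E} \partial (\af, \bt)$.
\end{ntn}

\begin{lem}\label{L:Section}
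For every $n \geq 0$ and every $\gm \in C_n$,
the set $\{ \af \in G \colon (\gm, \af) \in C_{n + 1} \}$ is comeager.
\end{lem}

\begin{proof}
The case $n = 0$ is immediate.
For $n \geq 1$, the Kuratowski-Ulam Theorem gives the conclusion
for at least one $\gm \in C_n$.
The set associated with $(u_1, \ldots, u_n, h) \cdot \gm$
is the conjugate by $h$ of the set associated with~$\gm$,
as one sees by applying $(u_1, \ldots, u_n, 1, h) \in \Gamma_{n + 1}$.
\end{proof}

The next proof is a version of the argument of~\cite{KR},
as modified in~\cite{BBM}.
It uses Effros's Theorem~\cite{Ef}:
if a Polish group $\Gamma$ acts continuously on a Polish space
and the orbit of a point $x$ is nonmeager,
then $N \cdot x$ is a neighborhood of $x$ relative to $\Gamma \cdot x$
for every neighborhood $N$ of $1$ in~$\Gamma$.

\begin{prp}\label{P:Tree}
Let $W \subset G$ be countably syndetic,
let $V$ be as in Lemma~\ref{L:Nonmeager},
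and let $\ep > 0$.
Then $Q = \{ \bt \in V \colon \partial (\bt, W^6) \geq \ep \}$ is meager.
\end{prp}

\begin{proof}
Suppose not.
Fix a complete metric $d$ which gives the topology of~$G$,
and put $\ep_m = 2^{- m - 2} \ep$.
We construct $\af_m \in W^2$, $\bt_m \in Q$, and $h_m \in G$,
for $m \geq 1$,
such that, with $\gm^{(m)} = (\bt_1, \af_1, \ldots, \bt_m, \af_m)$,
we have:
\begin{enumerate}
\item\label{T1}
$\gm^{(m)} \in C_{2 m}$.
\item\label{T2}
$\partial (h_m \gm h_m^{-1}, \, \gm) < \ep_m$
for every entry $\gm$ of $\gm^{(m - 1)}$.
\item\label{T3}
$\partial (h_m \af_m h_m^{-1}, \, \bt_m) < \ep_m$.
\item\label{T4}
$d (k h_m, k) < 2^{-m}$
for every $k = h_1^{e_1} \cdots h_{m - 1}^{e_{m - 1}}$
with $e_1, \ldots, e_{m - 1} \in \{ 0, 1 \}$.
\end{enumerate}

Suppose the first $m - 1$ steps have been carried out.
Since $Q$ is nonmeager,
Lemma~\ref{L:Section} provides $\bt_m \in Q$
with $(\gm^{(m - 1)}, \bt_m) \in C_{2 m - 1}$.
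Choose a symmetric neighborhood $N$ of $1$ in $\Gamma_{2 m - 1}$
such that, for all $(u_1, \ldots, u_{2 m - 1}, h) \in N$,
we have $\max_i \| u_i - 1 \| < \ep_m$
and $d (k h, k) < 2^{-m}$ for all $k$ as in~(\ref{T4}).
By Effros's Theorem,
$\bt_m$ has an open neighborhood $O \subset V$ such that
$(\gm^{(m - 1)}, \af) \in N \cdot (\gm^{(m - 1)}, \bt_m)$
whenever $\af \in O$ and $(\gm^{(m - 1)}, \af) \in C_{2 m - 1}$.
The set $W^2 \cap O$ is nonmeager.
Two applications of Lemma~\ref{L:Section}
therefore give $\af_m \in W^2 \cap O$ with
\[
(\gm^{(m - 1)}, \af_m) \in C_{2 m - 1}
\qquad \mbox{and} \qquad
(\gm^{(m - 1)}, \bt_m, \af_m) \in C_{2 m}.
\]
As $N$ is symmetric, some element of $N$
sends $(\gm^{(m - 1)}, \af_m)$ to $(\gm^{(m - 1)}, \bt_m)$.
Its last coordinate is the required~$h_m$.

By~(\ref{T4}), for each sequence $e = (e_l)_{l \geq 1}$ in $\{ 0, 1 \}$
the products $k_{e, l} = h_1^{e_1} \cdots h_l^{e_l}$
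converge to some $k_e \in G$.
We claim that if $e_1 = \cdots = e_m = 0$
and $\gm$ is $\af_m$ or $\bt_m$, then
\begin{equation}\label{Eq:Tail}
\partial (k_e \gm k_e^{-1}, \, \gm) \leq \ep / 8.
\end{equation}
For $l > m$, use~(\ref{T2}) to write
$h_l^{e_l} \gm h_l^{- e_l} = \Ad (u_l) \gm$
with $\| u_l - 1 \| < \ep_l$.
Set $y_m = 1$ and $y_l = k_{e, l - 1} (u_l) \, y_{l - 1}$.
By induction, $k_{e, l} \gm k_{e, l}^{-1} = \Ad (y_l) \gm$.
Since $\| y_l - y_{l - 1} \| < \ep_l$,
the $y_l$ converge in norm to a unitary $y$
with $\| y - 1 \| \leq \ep / 8$.
Passing to the limit in $\Aut (A)$
gives $k_e \gm k_e^{-1} = \Ad (y) \gm$,
and the claim follows.

There are uncountably many sequences,
so there are $e \neq f$ such that
$k_e$ and $k_f$ lie in the same left translate of~$W$.
Let $m$ be the first index at which they differ.
We may assume that $e_m = 1$ and $f_m = 0$.
Form $e'$ and $f'$ by replacing the first $m$ terms of $e$ and $f$
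with zeros.
Then $k = k_f^{-1} k_e$ lies in~$W^2$
and is equal to $k_{f'}^{-1} h_m k_{e'}$.
Using invariance of~$\partial$,
and then (\ref{Eq:Tail}) twice and~(\ref{T3}) once, we get
\[
\partial (k \af_m k^{-1}, \, \bt_m)
 = \partial \big( h_m k_{e'} \af_m k_{e'}^{-1} h_m^{-1}, \,
              k_{f'} \bt_m k_{f'}^{-1} \big)
 \leq 3 \ep / 8.
\]
But $k \af_m k^{-1} \in W^6$ and $\bt_m \in Q$,
a contradiction.
\end{proof}

\begin{thm}\label{T:Main}
Let $A$ be a separable unital C*-algebra with $A \otimes \OI \cong A$.
Then $\AI (A)$ is $292$-Steinhaus,
and so has the automatic continuity property.
\end{thm}

\begin{proof}
Let $W \subset G$ be countably syndetic.
By Lemma~\ref{L:St}(\ref{St1}),
the set $\{ u \in U_0 (A) \colon \Ad (u) \in W^2 \}$
is countably syndetic in $U_0 (A)$.
It is countably syndetic in $U (A)$ as well,
because separability makes $U (A) / U_0 (A)$ countable.
The algebra $A$ is properly infinite,
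so Theorem~\ref{T:Unitary} gives $\ep > 0$ such that
\begin{equation}\label{Eq:Small}
\Ad (u) \in W^{280}
\quad \mbox{whenever $u \in U (A)$ and $\| u - 1 \| < 2 \ep$.}
\end{equation}

Take $V$ as in Lemma~\ref{L:Nonmeager},
and let $E = \{ \bt \in G \colon \partial (\bt, W^6) < \ep \}$.
Then $E = E^{-1}$,
and $E$ is comeager in~$V$ by Proposition~\ref{P:Tree}.
Let $\af \in V$.
Both $E$ and $\af E$ are comeager
in the nonempty open set $V \cap \af V$,
so they intersect, and $\af \in E^2$.
Thus $\partial (\af, W^{12}) < 2 \ep$,
and (\ref{Eq:Small}) gives $\af \in W^{292}$.
\end{proof}

\begin{cor}\label{C:Closed}
Let $A$ be a separable unital C*-algebra with $A \otimes \OI \cong A$.
Let $H$ be a closed subgroup of $\Aut (A)$
which contains the group of asymptotically inner automorphisms
with countable index.
Then $H$ is Steinhaus in the point-norm topology.
\end{cor}

\begin{proof}
If $\Ad (u_t) \to \af$,
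then $\af \in \Ad (u_0) \AI (A)$,
and this coset depends only on the class of $u_0$ in $U (A) / U_0 (A)$.
So $\AI (A)$ has countable index in~$H$.
Now use Lemma~\ref{L:AInn}(\ref{AI3}), Theorem~\ref{T:Main},
and Lemma~\ref{L:St}(\ref{St3}).
\end{proof}

\section{Kirchberg algebras}\label{S:Kirch}

We begin by stating what we need from the classification theory.
See \cite{KP}, \cite{Ph1}, and Chapter~8 of~\cite{Rd}
for the first three parts,
and \cite{RSc} and~\cite{Dd} for the last.

\begin{thm}\label{T:Class}
Let $A$ be a unital Kirchberg algebra.
\begin{enumerate}
\item\label{K1}
$A \otimes \OI \cong A$.
\item\label{K2}
An automorphism $\af$ of $A$ is asymptotically inner
if and only if $[\af] = 1$ in the ring $KK (A, A)$.
\item\label{K3}
Every invertible element of $KK (A, A)$ which fixes $[1] \in K_0 (A)$
is the class of an automorphism.
\item\label{K4}
Suppose that $A$ satisfies the Universal Coefficient Theorem.
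Then the elements of $KK (A, A)$ which act as zero on $K_* (A)$
form an ideal with zero multiplication,
isomorphic to $\Ext (K_* (A), K_{* + 1} (A))$.
An automorphism $\af$ is approximately inner
if and only if $[\af] - 1$ lies in the subgroup
$\Pext (K_* (A), K_{* + 1} (A))$ of pure extensions.
\end{enumerate}
\end{thm}

\begin{thm}\label{T:Kirch}
Let $A$ be a unital Kirchberg algebra such that $KK (A, A)$ is countable.
Then $\Aut (A)$ is Steinhaus,
and so has the automatic continuity property.
\end{thm}

\begin{proof}
By Theorem~\ref{T:Class}(\ref{K2}),
the asymptotically inner automorphisms
are the kernel of the homomorphism $\af \mapsto [\af]$,
which has countable range.
Apply Theorem~\ref{T:Class}(\ref{K1}) and Corollary~\ref{C:Closed}.
\end{proof}

The hypothesis holds for every unital Kirchberg algebra
which satisfies the Universal Coefficient Theorem
and has finitely generated K-theory.
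In particular, it holds for $\mathcal{O}_n$, $2 \leq n \leq \infty$,
and for the simple Cuntz-Krieger algebras.
It also holds for the tensor product of $\OI$ with any UHF algebra.

\begin{cor}\label{C:Conseq}
Let $A$ be as in Theorem~\ref{T:Kirch}.
\begin{enumerate}
\item\label{C1}
The group $\Aut (A)$ has only one Polish group topology.
\item\label{C2}
Every action of $\Aut (A)$ on a compact metric space by homeomorphisms,
or on a separable metric space by isometries, is continuous.
\item\label{C3}
Every homomorphism from $\Aut (\OT) / \Inn (\OT)$
to a separable Hausdorff topological group is trivial.
\end{enumerate}
\end{cor}

\begin{proof}
For~(\ref{C1}),
the identity map to any other Polish group topology is continuous,
hence open.
For~(\ref{C2}),
the homeomorphism group of a compact metric space
(with uniform convergence)
and the isometry group of a separable metric space
(with pointwise convergence) are separable.
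For~(\ref{C3}),
$KK (\OT, \OT) = 0$,
so $\Inn (\OT)$ is dense in $\Aut (\OT)$.
\end{proof}

For approximately inner automorphisms we can give a complete answer.

\begin{thm}\label{T:Pext}
Let $A$ be a unital Kirchberg algebra
which satisfies the Universal Coefficient Theorem.
Then the following are equivalent:
\begin{enumerate}
\item\label{P1}
$\Pext (K_* (A), K_{* + 1} (A)) = 0$.
\item\label{P2}
$\Innb (A)$ is Steinhaus.
\item\label{P3}
$\Innb (A)$ has the automatic continuity property.
\item\label{P4}
Every homomorphism from $\Innb (A)$ to the circle is continuous.
\end{enumerate}
\end{thm}

\begin{proof}
Write $P = \Pext (K_* (A), K_{* + 1} (A))$.
By Theorem~\ref{T:Class}(\ref{K4}),
the formula $\sigma (\af) = [\af] - 1$
defines a homomorphism from $\Innb (A)$ to the additive group~$P$.
For $x \in P$, the element $1 + x$ has inverse $1 - x$
and acts as the identity on K-theory.
So $\sigma$ is surjective, by Theorem~\ref{T:Class}(\ref{K3}).
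Its kernel is the group of asymptotically inner automorphisms.

If $P = 0$, then Corollary~\ref{C:Closed} gives~(\ref{P2}).
Lemma~\ref{L:St}(\ref{St2}) shows that (\ref{P2}) implies~(\ref{P3}),
and (\ref{P4}) is a special case of~(\ref{P3}).
If $P \neq 0$, choose a nontrivial homomorphism $\chi \colon P \to \T$.
Then $\chi \circ \sigma$ is nontrivial
but is trivial on the dense subgroup $\Inn (A)$,
so (\ref{P4}) fails.
\end{proof}

\begin{exa}\label{E:Fail}
Let $A$ be the unital Kirchberg algebra
which satisfies the Universal Coefficient Theorem
and has $K_0 (A) = \Z \big[ \frac{1}{2} \big]$, $[1] = 1$,
and $K_1 (A) = \Z$.
Because $K_* (A)$ is torsion free,
\[
\Pext (K_* (A), K_{* + 1} (A))
 = \Ext (K_* (A), K_{* + 1} (A))
 = \Ext \big( \Z \big[ \tfrac{1}{2} \big], \Z \big)
 \neq 0.
\]
An automorphism acts trivially on $K_0 (A)$ and by a sign on $K_1 (A)$.
So $\Innb (A)$ has index $2$ in $\Aut (A)$,
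and by Theorem~\ref{T:Pext} it has a discontinuous character.
The induced representation
is a discontinuous homomorphism from $\Aut (A)$ to $U (M_2)$.
\end{exa}

\begin{rmk}
Our methods do not decide automatic continuity
for the automorphism group of a UHF algebra,
of the Jiang-Su algebra,
or of the hyperfinite factor of type~II$_1$.
In the presence of a tracial state,
Lemma~\ref{L:Diag} can only be expected to give a corner of small trace,
and the number of conjugates of this corner needed to span the algebra
is then no longer bounded.
The model of Section~\ref{S:Model} is also specific
to the infinite case.
\end{rmk}

\end{document}
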